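\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\fF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rel}{Rel}

\title[The conjugacy ratio conjecture]{Abelian structure in balls and \\ the conjugacy ratio conjecture}
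\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of P.~M.~Neumann, a finite group with many conjugacy classes is close to abelian. We prove an analogue for balls in an arbitrary finitely generated group. If $G=\langle S\rangle$ is not virtually abelian, then the number of conjugacy classes meeting the ball of radius $n$ is at most $13\sqrt{\log|S|/\log n}$ times the size of that ball. This proves the conjugacy ratio conjecture of Ciobanu, Cox, and Martino for all groups and all generating sets.

We complement this with two examples in which conjugacy classes are unexpectedly scarce. The first is a linear group, not virtually solvable, whose conjugacy growth rate is the square root of its growth rate. This answers a question of Breuillard, Cornulier, Lubotzky, and Meiri. The second is an amenable group with exponential growth and linear conjugacy growth. This disproves a conjecture of Guba and Sapir.
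\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A group with many conjugacy classes ought to be nearly commutative. For finite groups, this principle is made precise by the following result of P.~M.~Neumann.

\begin{theorem}[\cite{Neumann}]\label{thm:neumann}
If a finite group $G$ has at least $\delta|G|$ conjugacy classes, then it has normal subgroups $H\leq K$ such that $K/H$ is abelian and both $|H|$ and $[G:K]$ are bounded in terms of $\delta$.
\end{theorem}

In an infinite group, it is natural to count inside balls. Throughout, $G$ is a group generated by a finite set $S$ with $1\in S=S^{-1}$ and $|S|\geq2$. We write $b(n):=|S^n|$ for the \emph{growth function}. The \emph{conjugacy growth function} $c(n)$ is the number of conjugacy classes of $G$ that meet $S^n$. Ciobanu, Cox, and Martino call $\limsup_n c(n)/b(n)$ the \emph{conjugacy ratio} of $(G,S)$, and they proposed the following counterpart of Theorem~\ref{thm:neumann}.

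\begin{conjecture}[\cite{CCM}]\label{conj:ccm}
The conjugacy ratio of $(G,S)$ is positive if and only if $G$ is virtually abelian.
\end{conjecture}

The ``if'' direction is elementary. The converse was verified in \cite{CCM} for hyperbolic groups, for right-angled Artin groups and the lamplighter group with their standard generators, and for residually finite groups with $b(n+1)/b(n)\to1$. Tointon \cite{Tointon} removed residual finiteness from the last of these results. See also \cite{DingYang} for recent counting results in acylindrically hyperbolic groups. These arguments need either almost invariant balls or specific information about the geometry of the group.

Our main result needs neither, and it uses only a single radius.

\begin{theorem}\label{thm:main}
Let $k:=|S|$, and let $r$ and $n$ be positive integers with $n\geq k^{3r^2}$. If
\[c(n)>\frac6r\,b(n),\]
then $G$ has an abelian subgroup of index at most $r^{2kr}$.
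\end{theorem}

We record two consequences. In the first, the rate of decay does not depend on the group.

\begin{corollary}\label{cor:main}
Conjecture~\ref{conj:ccm} is true. Moreover, if $G$ is not virtually abelian, then
\[\frac{c(n)}{b(n)}\leq13\sqrt{\frac{\log|S|}{\log n}}\qquad\text{for every }n\geq2.\]
\end{corollary}

\begin{corollary}\label{cor:limit}
For every finitely generated group, $c(n)/b(n)$ converges, and its limit does not depend on $S$.
\end{corollary}

The plan of the proof comes from Schildkraut's work \cite{Schildkraut} on abelian structure in approximate groups. There, an element with few conjugates in a set is shown to have a large centralizer, and one passes to centralizers repeatedly until what remains is abelian. A ball may be very far from an approximate group, since almost all of it may lie near its boundary. Our main new ingredient, Proposition~\ref{prop:boundary}, shows that the conjugacy classes confined to the boundary are nevertheless always few.

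\subsection{Complement: linear groups}

Corollary~\ref{cor:main} raises the question of how small $c(n)/b(n)$ can be. Without hypotheses on $G$, there is essentially no restriction \cite{Osin,HullOsin}. In familiar classes of groups, however, $c(n)$ and $b(n)$ have been expected to stay close. Breuillard, Cornulier, Lubotzky, and Meiri proved that a linear group which is not virtually solvable has exponential conjugacy growth, and they asked whether more is true.

\begin{question}[\cite{BCLM}]\label{qn:bclm}
If $G$ is linear and not virtually solvable, must $\liminf_nc(n)^{1/n}$ equal $\lim_nb(n)^{1/n}$?
\end{question}

Equality holds in free groups, and also in the solvable Baumslag--Solitar groups with their standard generators \cite{CEH}. We show that it can fail.

\begin{theorem}\label{thm:linear}
There is a finitely presented group $G\leq\GL_5(\ZZ[1/3])$, not virtually solvable, with a generating set for which $b(n)=9^{n+o(n)}$ and $c(n)=3^{n+o(n)}$.
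\end{theorem}

\subsection{Complement: amenable groups}

Guba and Sapir made a qualitative prediction of the same kind.

\begin{conjecture}[\cite{GubaSapir}]\label{conj:gs}
Every amenable group of exponential growth has exponential conjugacy growth.
\end{conjecture}

This was proved for polycyclic groups by Hull \cite{Hull} and for solvable groups by Breuillard and Cornulier \cite{BC}. It fails already for elementary amenable groups.

\begin{theorem}\label{thm:amenable}
There is a two-generator group $G=N\rtimes\ZZ$, with $N$ locally finite, such that $b(2n)\geq2^n$ and $c(n)\leq2n+\sqrt n$ for all large $n$.
\end{theorem}

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:approach} we give the centralizer argument, and we reduce Theorem~\ref{thm:main} and its corollaries to Proposition~\ref{prop:boundary}. That proposition is proved in Section~\ref{sec:boundary}. Sections~\ref{sec:linear} and~\ref{sec:amenable} contain the constructions for Theorems~\ref{thm:linear} and~\ref{thm:amenable}. They are independent of each other and of the main proof. Section~\ref{sec:conclusion} discusses what remains open.

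\section{Preliminaries}\label{sec:prelim}

We denote the centralizer of $g\in G$ by $C(g)$ and its conjugacy class by $\Conj(g)$. The \emph{length} $|g|$ is the least $m\geq0$ with $g\in S^m$. The \emph{length of a conjugacy class} is the least length of its elements. Let $\Sigma_m$ be the set of elements of length exactly $m$, and let $c_=(m)$ be the number of conjugacy classes of length exactly $m$.

\begin{lemma}\label{lem:cosets}
For every subgroup $H\leq G$, the ball $S^r$ meets at least $\min(r+1,[G:H])$ right cosets of $H$.
\end{lemma}
\begin{proof}
The sets $H\subset HS\subset HS^2\subset\cdots$ are unions of right cosets, and they increase strictly until they reach $G$.
\end{proof}

For a positive integer $r$, we put
\[X_r:=\{g\in G:|\Conj(g)|\leq r\}.\]
This set is symmetric and contains $1$, and a product of two of its elements lies in $X_{r^2}$.

\section{The strategy, and a finite model}\label{sec:approach}

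The arguments of \cite{Schildkraut} are driven by the inequality
\begin{equation}\label{eq:pivot}
|A^2\cap C(g)|\cdot|A^3\cap\Conj(g)|\geq|A|,
\end{equation}
which holds for a finite symmetric set $A$ and $g\in A$ \cite[Lemma~5.1]{Schildkraut}. It is an instance of Helfgott's orbit--stabilizer theorem for sets \cite[Lemma~4.1]{Helfgott}, and it comes from counting the fibers of $x\mapsto x^{-1}gx$. Read in one direction, it says that passing to $C(g)$ costs at most the number of conjugates of $g$. We first use this principle in a finite group, and then explain what changes in a ball.

\subsection{Finite groups with many conjugacy classes}

We begin with a variant of Theorem~\ref{thm:neumann}.

\begin{proposition}\label{prop:finite}
If $G$ is finite and has more than $2|G|/r$ conjugacy classes, then it has an abelian subgroup of index at most $r^{2kr}$, where $k=|S|$.
\end{proposition}

The proof has two steps. Ruzsa's covering argument produces a subgroup of small index generated by a few elements with small conjugacy classes. We then centralize those elements one at a time. Arguments of this type go back to \cite{Neumann}; see also \cite{Tointon}. We state the outcome in a form that applies to infinite groups as well.

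\begin{lemma}\label{lem:abelian}
Let $n\geq r$. If $|X_r\cap S^{n-r}|>b(n)/r$, then $G$ has an abelian subgroup of index at most $r^{2kr}$.
\end{lemma}
\begin{proof}
Start with $T=\{1\}$. As long as there are $t\in T$ and $s\in S$ with $ts\notin X_r^2T$, add one such product $ts$ to $T$. At every stage $T\subset S^{|T|-1}$, and the sets $X_rt$ for $t\in T$ are pairwise disjoint. If $|T|$ ever reached $r$, then $S^n$ would contain $r$ disjoint translates of $X_r\cap S^{n-r}$, contrary to hypothesis. So the process stops with $|T|<r$ and $TS\subset X_r^2T$.

For each $(t,s)\in T\times S$, choose $x\in X_r^2$ with $ts\in xT$. List the chosen elements as $x_1,\ldots,x_p$, where $p\leq k(r-1)$, and let $H$ be the subgroup they generate. Then $HTS\subset HT$, so $HT=G$ and $[G:H]<r$.

Set $H_0:=H$ and $H_i:=H_{i-1}\cap C(x_i)$. Since $x_i$ has at most $r^2$ conjugates, we have $[H_{i-1}:H_i]\leq r^2$. The group $H_p$ is the center of $H$, and its index in $G$ is at most $r\cdot r^{2k(r-1)}\leq r^{2kr}$.
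\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
At most $|G|/r$ classes have more than $r$ elements, so $|X_r|>|G|/r$. Apply Lemma~\ref{lem:abelian} with $n$ so large that $S^{n-r}=G$.
\end{proof}

\subsection{Passing to balls}

Applying \eqref{eq:pivot} to $A=S^n$ would require knowledge of $S^{3n}$, which may be exponentially larger than $S^n$. We therefore conjugate only by short elements.

\begin{lemma}\label{lem:pivot}
If $|g|\leq n-2r$ and $|\Conj(g)\cap S^n|\leq r$, then $g\in X_r$.
\end{lemma}
\begin{proof}
The map $x\mapsto x^{-1}gx$ sends $S^r$ into $\Conj(g)\cap S^n$, and its fibers are the right cosets of $C(g)$. Hence $S^r$ meets at most $r$ such cosets. Lemma~\ref{lem:cosets} gives $[G:C(g)]\leq r$.
\end{proof}

This leaves the classes of length greater than $n-2r$. When $b(n+1)/b(n)\to1$, there are few such classes simply because there are few such elements. In general we use the following inequality, which holds in every group.

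\begin{proposition}\label{prop:boundary}
For all integers $m\geq j\geq1$,
\[c_=(m)\leq\left(1+\frac{|\Sigma_j|}{\lfloor m/j\rfloor}\right)|\Sigma_{m-j}|.\]
\end{proposition}

The point is that one quantity, $c_=(m)$, is compared with many disjoint spheres at once. We prove the proposition in Section~\ref{sec:boundary}.

\subsection{Proofs of the main theorem and its corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:boundary}]
Put $\ell:=r^2$. Since $k^{2\ell}\geq4^\ell\geq3\ell$, we have $n\geq3\ell k^\ell\geq\ell k^\ell+2r$.

Suppose that $n-2r<m\leq n$ and $1\leq j\leq\ell$. Then $\lfloor m/j\rfloor\geq k^\ell\geq|\Sigma_j|$, so Proposition~\ref{prop:boundary} gives $c_=(m)\leq2|\Sigma_{m-j}|$. Averaging over $j$, we get $c_=(m)\leq2b(n)/\ell$. Summing over the $2r$ values of $m$, we get
\[c(n)-c(n-2r)\leq\frac4r\,b(n).\]

Distinct classes are disjoint, so at most $b(n)/r$ of them have more than $r$ elements in $S^n$. By Lemma~\ref{lem:pivot}, every other class of length at most $n-2r$ meets $X_r\cap S^{n-2r}$. Thus
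\begin{equation}\label{eq:exceptional}
\text{all but at most $5b(n)/r$ of the classes meeting $S^n$ also meet $X_r\cap S^{n-2r}$.}
\end{equation}
If $c(n)>6b(n)/r$, it follows that $|X_r\cap S^{n-2r}|>b(n)/r$, and Lemma~\ref{lem:abelian} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Suppose that $G$ is not virtually abelian, and put $x:=\sqrt{\log n/(3\log k)}$. If $x\geq6$, then Theorem~\ref{thm:main} with $r=\lfloor x\rfloor\geq6x/7$ gives $c(n)/b(n)\leq7/x$. If $x<6$, the same bound is trivial. The stated inequality follows because $7\sqrt3<13$.

Conversely, let $A$ be an abelian subgroup of finite index $q$. Each element of $A$ has at most $q$ conjugates. By Lemma~\ref{lem:cosets}, every coset of $A$ has a representative in $S^q$. Hence $|A\cap S^n|\geq b(n-q)/q\geq b(n)/(qk^q)$ for $n\geq q$, and so $c(n)/b(n)\geq q^{-2}k^{-q}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
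By Corollary~\ref{cor:main}, we may assume that $G$ is virtually abelian. (This case belongs to the setting of \cite{Tointon}; we give the short argument.) By Pansu's theorem \cite{Pansu}, $b(n)$ is asymptotic to a constant times a power of $n$. So $b(n+1)/b(n)\to1$, and every subgroup $H$ has asymptotic density $1/[G:H]$ in the balls.

The elements with finitely many conjugates form a subgroup $F$, which is finitely generated. Hence its centralizer $U$ has some finite index $r_0$, and $g\in F$ if and only if $C(g)\supset U$. For each of the finitely many subgroups $V\supset U$, the set $\{g:C(g)\supset V\}$ is a subgroup. By inclusion--exclusion, each set $\{g:C(g)=V\}$ has a density independent of $S$. Therefore
\begin{equation}\label{eq:average}
\frac1{b(n)}\sum_{g\in F\cap S^n}\frac1{|\Conj(g)|}
\end{equation}
converges to a limit independent of $S$.

A finite class of length at most $n-2r_0$ lies entirely in $S^n$, and so contributes exactly $1$ to the sum. At most $b(n)-b(n-2r_0)=o(b(n))$ other finite classes meet $S^n$. By \eqref{eq:exceptional}, only $o(b(n))$ infinite classes meet $S^n$. So $c(n)/b(n)$ differs from \eqref{eq:average} by $o(1)$.
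\end{proof}

\section{Counting conjugacy classes of a given length}\label{sec:boundary}

We now prove Proposition~\ref{prop:boundary}. A shortest representative of a conjugacy class may be rotated freely, so any block of it can be moved to the end and deleted. The difficulty is that many classes could lead to the same shortened element. We control this by recording only the multiset of blocks, which rotation does not change.

The count then becomes a commutative one. Choosing lexicographically least exponent vectors is a device familiar from sumsets in abelian semigroups \cite{NathansonRuzsa}. The final double count is the one used to bound the shadow of a family of monomials.

\begin{proof}[Proof of Proposition~\ref{prop:boundary}]
Fix $j$. A \emph{marked factorization} of $g\in G$ is an expression
\[g=x_1\cdots x_p\qquad\text{with}\qquad|x_1|+\cdots+|x_p|=|g|,\]
in which exactly $\lfloor|g|/j\rfloor$ of the factors are marked, and every marked factor lies in $\Sigma_j$. Cutting up a geodesic word shows that one exists. Its \emph{content} is the vector in $\ZZ_{\geq0}^{\Sigma_j}$ whose $\sigma$-coordinate is the number of marked factors equal to $\sigma$.

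Order $\ZZ^{\Sigma_j}$ lexicographically, and note that this order is translation-invariant. Write $e_\sigma$ for the standard basis vectors. Let $\mu(g)$ be the least content of a marked factorization of $g$. For a conjugacy class $\cC$ of length $m$, let
\[\mu(\cC):=\min\{\mu(g):g\in\cC\cap\Sigma_m\}.\]
The coordinates of $\mu(\cC)$ sum to $L:=\lfloor m/j\rfloor$. For $h\in\Sigma_{m-j}$, the coordinates of $\mu(h)$ sum to $L-1$.

We claim that, whenever $\mu(\cC)_\sigma>0$, there is some $h\in\Sigma_{m-j}$ with
\begin{equation}\label{eq:delete}
h\sigma\in\cC\qquad\text{and}\qquad\mu(h)+e_\sigma=\mu(\cC).
\end{equation}
Take a marked factorization of an element of $\cC\cap\Sigma_m$ with content $\mu(\cC)$. Permute its factors cyclically so that a marked copy of $\sigma$ comes last, and write the new product as $h\sigma$. This element lies in $\cC$, so its length is at least $m$. The lengths of the factors still sum to $m$. Hence $|h\sigma|=m$ and $|h|=m-j$, and the factors other than the last form a marked factorization of $h$. This gives $\mu(h)\leq\mu(\cC)-e_\sigma$.

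On the other hand, appending a marked $\sigma$ to any marked factorization of $h$ gives a marked factorization of $h\sigma\in\cC\cap\Sigma_m$. So $\mu(\cC)\leq\mu(h)+e_\sigma$, which proves \eqref{eq:delete}.

Choose one such $h$ for each pair $(\cC,\sigma)$ with $\mu(\cC)_\sigma>0$. The map $(\cC,\sigma)\mapsto(h,\sigma)$ is injective, because $\cC=\Conj(h\sigma)$. Consequently
\[L\,c_=(m)=\sum_{\cC}\sum_{\sigma\in\Sigma_j}\mu(\cC)_\sigma\leq\sum_{h\in\Sigma_{m-j}}\sum_{\sigma\in\Sigma_j}\big(\mu(h)_\sigma+1\big)=|\Sigma_{m-j}|\big(L-1+|\Sigma_j|\big).\]
Dividing by $L$ finishes the proof.
\end{proof}

\section{A linear group with few conjugacy classes}\label{sec:linear}

Rotations account for at most $n$ conjugates of a word of length $n$. To prove Theorem~\ref{thm:linear}, we need typical elements to have exponentially many conjugates in the ball. We obtain them by conjugating by exponentially large powers of a unipotent element.

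Let $R:=\ZZ[1/3][\eps]/(\eps^2)$, and let $G_0$ be the group of affine maps
\[x\mapsto\lambda x+v,\qquad\lambda=3^m(1+a\eps),\quad m,a\in\ZZ,\quad v\in R.\]
Since $R\cong\ZZ[1/3]^2$, this is a subgroup of $\GL_3(\ZZ[1/3])$. The maps with $m=0$ and $v\in\ZZ+\ZZ\eps$ form an integer Heisenberg group. The group $G_0$ is an ascending HNN extension of it, with stable letter $x\mapsto3x$, and so is finitely presented.

Let $S_0$ consist of the identity, the map $x\mapsto(1+\eps)x$, the nine maps $x\mapsto3x+d$ with $d\in D:=\{0,1,2\}+\{0,1,2\}\eps$, and the inverses of these maps. This set generates $G_0$. Write $b_0$ and $c_0$ for the two growth functions of $(G_0,S_0)$.

\begin{lemma}\label{lem:elements}
We have $b_0(n)=9^{n+o(n)}$. At most $3^{n+o(n)}$ elements of $S_0^n$ have $m=0$.
\end{lemma}
\begin{proof}
Products of $n$ maps of the form $x\mapsto3x+d$ give $9^n$ distinct elements.

For the upper bounds, take a word of length $n$, and let $[e,e+\rho]$ be the range of the exponent $m$ along its prefixes. Then $\rho\leq n$, and $\rho\leq n/2$ if the whole word has $m=0$. The translation part $v$ is a sum of at most $n$ terms $\pm3^i(1+a'\eps)d$, with $e\leq i\leq e+\rho$, $|a'|\leq n$, and $d\in D$. So both coordinates of $3^{-e}v$ are integers of size $O(n^23^\rho)$. There are only $n^{O(1)}$ choices for $(m,a,e,\rho)$, and both bounds follow.
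\end{proof}

\begin{lemma}\label{lem:classes}
We have $c_0(n)=3^{n+o(n)}$.
\end{lemma}
\begin{proof}
Conjugation by $x\mapsto\lambda'x+u$ fixes $\lambda$ and replaces $v$ by $\lambda'v+(1-\lambda)u$. Fix $\lambda$ with $m>0$, put $M:=3^m-1$, and write $v=v_0+v_1\eps$. Since $\ZZ[1/3]/M\ZZ[1/3]\cong\ZZ/M\ZZ$, conjugating by a translation brings $v_0$ into $\{0,\ldots,M-1\}$.

Next take $\lambda'=1+i\eps$ and $u=u_1\eps$, with $i\in\ZZ$ and $u_1\in\ZZ[1/3]$. This fixes $v_0$ and adds $iv_0-Mu_1$ to $v_1$. So the number of classes with linear part $\lambda$ is at most
\[\sum_{v_0=0}^{M-1}\gcd(v_0,M)\leq\sum_{q\mid M}q\cdot\frac Mq=M^{1+o(1)},\]
by the divisor bound. Taking inverses handles $m<0$, and Lemma~\ref{lem:elements} handles $m=0$. Since $|m|,|a|\leq n$ on $S_0^n$, we obtain $c_0(n)\leq3^{n+o(n)}$.

For the lower bound, the maps $x\mapsto3^nx+v_0$ with $v_0\in\{0,\ldots,3^n-2\}$ lie in $S_0^n$. Modulo $3^n-1$, conjugation can only multiply $v_0$ by a power of $3$. So each class contains at most $n$ of these maps.
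\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $F_2\leq\SL_2(\ZZ)$ be free of rank two, and let $G:=G_0\times F_2\leq\GL_5(\ZZ[1/3])$. Generate $G$ by $S_0$ together with a basis of $F_2$ and its inverses. The ball of radius $i$ in $F_2$ has fewer than $2\cdot3^i$ elements. Therefore
\[b_0(n)\leq b(n)\leq\sum_{i=0}^n2\cdot3^i\,b_0(n-i),\qquad c_0(n)\leq c(n)\leq\sum_{i=0}^n2\cdot3^i\,c_0(n-i).\]
Now apply Lemmas~\ref{lem:elements} and~\ref{lem:classes}.
\end{proof}

\section{An amenable group with few conjugacy classes}\label{sec:amenable}

We prove Theorem~\ref{thm:amenable} by imposing relations on $N\rtimes\langle t\rangle$ at a rapidly increasing sequence of scales, in the spirit of the amenable examples of Ol'shanskii, Osin, and Sapir \cite{OOS}. In the limit, each coset $Nt^m$ with $m\neq0$ will be a single conjugacy class. To keep $N$ infinite, we maintain an infinite shift space of homomorphisms to a finite group. Such spaces were studied by Silver and Williams \cite{SilverWilliams}.

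\subsection{Models, and the proof of the theorem}

Let $\fF$ be the free group on $(a_i)_{i\in\ZZ}$, let $\tau$ be its automorphism $a_i\mapsto a_{i+1}$, and let $\fF_K:=\langle a_{-K},\ldots,a_K\rangle$. For a group $\Phi$, a sequence $\xi\in\Phi^\ZZ$, and $w\in\fF$, let $w(\xi)\in\Phi$ be the result of substituting $\xi_i$ for each $a_i$. The shift $(T\xi)_i:=\xi_{i+1}$ satisfies $(\tau w)(\xi)=w(T\xi)$. A \emph{$K$-window} of a sequence is a string of $2K+1$ consecutive entries.

\begin{definition}
Let $\Phi$ be a non-abelian finite simple group. Let $A$ and $B$ be finite strings over $\Phi$ such that $AB\neq BA$ as strings, and such that the entries of each string generate $\Phi$. Let $Y\subset\Phi^\ZZ$ be the set of bi-infinite concatenations of $A$ and $B$, with the origin placed anywhere. We call $(\Phi,Y)$ a \emph{model}, and we set
\[\Rel(Y):=\{w\in\fF:w(\xi)=1\text{ for all }\xi\in Y\}.\]
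\end{definition}

The set $Y$ is compact, shift-invariant, and infinite. The subgroup $\Rel(Y)$ is normal and $\tau$-invariant. The quotient $\fF/\Rel(Y)$ is infinite, because the points of $Y$ give distinct homomorphisms from it to $\Phi$. The image of each $\fF_K$ in this quotient embeds in a finite power of $\Phi$.

The next lemma is one step of the construction. It matters that $\Phi'$ is chosen before $R$.

\begin{lemma}\label{lem:step}
Let $(\Phi,Y)$ be a model and let $K\geq1$. There is a group $\Phi'$ such that, for every integer $R\geq K$, some model $(\Phi',Y')$ has the following properties.
\begin{enumerate}[(1)]
\item $\Rel(Y)\cap\fF_R\subset\Rel(Y')$.
\item If $f,g\in\fF_K$ have the same order modulo $\Rel(Y)$, then $g\equiv x^{-1}fx$ modulo $\Rel(Y')$ for some $x\in\fF$.
\item If $f\in\fF_K$ and $1\leq m\leq K$, then $f\equiv x^{-1}\tau^m(x)$ modulo $\Rel(Y')$ for some $x\in\fF$.
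\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:amenable} assuming Lemma~\ref{lem:step}]
Begin with any model $(\Phi_0,Y_0)$ and with $K_0:=1$. Given $(\Phi_l,Y_l)$ and $K_l$, obtain $\Phi_{l+1}$ from the lemma. Put $R_l:=\max(K_l,|\Phi_{l+1}|^2)$, and obtain $Y_{l+1}$ from the lemma with $R=R_l$. Since $\fF_{K_l}$ is finite modulo $\Rel(Y_{l+1})$, finitely many elements $x$ suffice in (2) and (3). Choose $K_{l+1}>R_l$ so that $\fF_{K_{l+1}}$ contains $\tau^m(x)$ for each of these $x$ and each $0\leq m\leq K_l$.

By (1), the subgroups $\Rel(Y_l)\cap\fF_{R_l}$ increase with $l$. Their union $M$ consists of the words lying in $\Rel(Y_l)$ for all large $l$, so it is normal and $\tau$-invariant. By our choice of $K_{l+1}$, all the congruences supplied by (2) and (3) hold modulo $M$. Define
\[N:=\fF/M,\qquad G:=N\rtimes\langle t\rangle,\qquad txt^{-1}=\tau(x),\qquad S:=\{1,a_0^{\pm1},t^{\pm1}\},\]
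where $t$ has infinite order. Each $\fF_{R_l}$ has finite image in $N$, so $N$ is locally finite.

\smallskip
\noindent\textbf{Conjugacy growth.}
For $f\in N$ and $m\geq1$, property (3) gives $x\in N$ with $ft^m=x^{-1}t^mx$. Taking inverses as well, we see that $S^n\setminus N$ meets exactly $2n$ conjugacy classes.

Now let $R_{l-1}<n\leq R_l$. Every element of $S^n\cap N$ is represented by a word in $\fF_{R_l}\subset\fF_{K_{l+1}}$. By (1), the order of such a word modulo $\Rel(Y_{l+1})$ divides $|\Phi_l|$. By (2), applied at the next step, words of equal order are conjugate in $N$. So $S^n\cap N$ meets at most $|\Phi_l|\leq\sqrt{R_{l-1}}\leq\sqrt n$ classes.

\smallskip
\noindent\textbf{Growth.}
Suppose that $N$ were finite. Then $G$ would be finitely presented, so $M$ would be normally generated by the $\tau$-translates of finitely many words. These words lie in a common $\Rel(Y_l)$, so $N$ would surject onto the infinite group $\fF/\Rel(Y_l)$. Hence $N$ is infinite.

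We finish with Milnor's argument \cite{Milnor}. Suppose that two of the $2^n$ products
\[a_0^{\delta_0}t\cdots a_0^{\delta_{n-1}}t=a_0^{\delta_0}a_1^{\delta_1}\cdots a_{n-1}^{\delta_{n-1}}t^n,\qquad\delta_i\in\{0,1\},\]
coincide in $G$. If $i$ is the last index at which they differ, then $a_i$ lies in the finite subgroup $H:=\langle a_0,\ldots,a_{i-1}\rangle$ of $N$. So $\tau(H)\subset H$, whence $\tau(H)=H$ and $N=H$. This contradiction shows that $b(2n)\geq2^n$.
\end{proof}

\subsection{The inductive step}

We use two classical facts.
\begin{itemize}
\item (Jordan; see \cite[Section~3.3]{DM}.) Suppose that a primitive permutation group on a finite set $\Omega$ has a nontrivial element moving at most $q$ points. If $|\Omega|$ is large enough in terms of $q$, then the group contains $\Alt(\Omega)$.
\item (Hall \cite{Hall}.) Suppose that $\pi_1,\ldots,\pi_q$ are epimorphisms from a group onto a non-abelian finite simple group $\Phi$, and that no two differ by an automorphism of $\Phi$. Then $(\pi_1,\ldots,\pi_q)$ maps onto $\Phi^q$.
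\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
\textbf{A periodic sequence and its perturbations.}
Choose a periodic concatenation $y\in Y$, of period $P$, which contains the consecutive pair $AB$ and every $K$-window that occurs in $Y$. Replace one such $AB$ by $BA$. This gives $y'\in Y$, which differs from $y$ in a finite nonempty set of positions.

Define a $P$-periodic sequence $p$ over $\Phi^P\times\Phi^P$ by
\[p_i:=\big((y_{i+j})_{0\leq j<P},\ (y_{i+j})_{0\leq j<P}\big).\]
For $0\leq j<P$, obtain $p^{(j)}$ from $p$ by replacing $y_{i+j}$ with $y'_{i+j}$ in coordinate $j$ of the second tuple, for every $i$. Each of the $2P$ coordinate sequences of $p^{(j)}$ lies in $Y$. At any position, the first $P$ of them display all the $K$-windows of $Y$. Hence, for all $i$ and $j$,
\begin{equation}\label{eq:orders}
\begin{gathered}
w(T^ip^{(j)})=1\text{ for every }w\in\Rel(Y),\text{ and}\\
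\text{for $f\in\fF_K$, the order of $f(T^ip^{(j)})$ equals the order of $f$ modulo $\Rel(Y)$.}
\end{gathered}
\end{equation}

Let $\Psi_0$ be the group generated by the entries of $p$, and let $\Psi_1\supset\Psi_0$ be generated by the entries of all the $p^{(j)}$. The group $\Psi_1$ contains a nontrivial element of each simple factor of $1\times\Phi^P$, and $\Psi_0$ projects onto each factor. So $\Psi_1\supset1\times\Phi^P$. Since $\Psi_0$ lies in the diagonal and $\Phi^P$ has trivial center, every nontrivial element of $\Psi_0$ has a $\Psi_1$-conjugate outside $\Psi_0$.

\smallskip
\noindent\textbf{The group $\Phi'$.}
Let $\Psi_1$ act freely on a finite set $\Omega$ with a large even number of orbits, so that $\Psi_1\leq\Alt(\Omega)$. Let $Z$ be the centralizer of $\Psi_0$ in $\Sym(\Omega)$, and let $\Phi'$ be generated by the groups $z\Psi_1z^{-1}$ with $z\in Z$. We claim that $\Phi'=\Alt(\Omega)$.

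Call a tuple of points \emph{split} if its entries lie in distinct $\Psi_0$-orbits. The group $Z$ is transitive on split $4$-tuples. Fix $\psi\in\Psi_1\setminus\Psi_0$. If $\alpha$ and $\beta$ lie in distinct $\Psi_1$-orbits, then $(\alpha,\beta,\psi\alpha,\psi\beta)$ is split. So the first half of any split $4$-tuple is sent to its second half by some $z\psi z^{-1}$. Passing through a third pair, we see that all split pairs lie in one $\Phi'$-orbit.

Any other pair of distinct points has the form $(\alpha,u\alpha)$ with $1\neq u\in\Psi_0$. It is sent to a split pair by any $\psi'\in\Psi_1$ with $\psi'u\psi'^{-1}\notin\Psi_0$. Thus $\Phi'$ is $2$-transitive.

Finally, let $z\in Z$ exchange two $\Psi_0$-orbits that lie in different $\Psi_1$-orbits, and fix all other points. Since $\psi$ does not preserve the support of $z$, the element $z\psi z^{-1}\psi^{-1}\in\Phi'$ is nontrivial. It moves at most $4|\Psi_0|$ points, so the claim follows from Jordan's theorem.

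\smallskip
\noindent\textbf{The space $Y'$.}
Now let $R\geq K$ be given. Call the finitely many sequences $zp^{(j)}z^{-1}$, with $z\in Z$, \emph{excursions}. Each agrees with $p$ outside a finite interval, because $z$ centralizes $\Psi_0$. Shift the excursions by multiples of $P$ so that these intervals are more than $2R$ apart. Let $p^*$ agree with each shifted excursion on its interval, and with $p$ elsewhere.

Choose a large multiple $L>6R$ of $P\cdot K!$. After a further shift by a multiple of $P$, we may assume that $p^*$ differs from $p$ only within $[L/3+P,2L/3)$. Let $U_0$ and $U_1$ be the restrictions of $p$ and $p^*$ to $[0,L)$, and let $e:=|\Phi'|$. Let $Y'$ be the set of bi-infinite concatenations of the strings
\[A':=U_1^eU_0^e\qquad\text{and}\qquad B':=U_1^eU_0^{2e}.\]
The entries of $U_1$ generate $\Phi'$, and $U_1\neq U_0$, so $(\Phi',Y')$ is a model. Every $R$-window in $Y'$ occurs in an excursion. Hence (1) follows from \eqref{eq:orders}.

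For $\xi\in Y'$, consider the set $\Delta(\xi):=\{i:\xi_i\neq\xi_{i+P}\}$. It is a union of translates of one fixed nonempty subset of $[L/3,2L/3)$, with one translate for each block $U_1$. Two points of the same translate are less than $L/3$ apart, while points of different translates are more than $2L/3$ apart. So $\Delta(\xi)$ locates the blocks $U_1$, and thereby determines $\xi$. It also follows that the decomposition of $\xi$ into copies of $A'$ and $B'$ is unique and can be read off locally.

We next claim that every locally constant function $Y'\to\Phi'$ has the form $\xi\mapsto x(\xi)$ for some $x\in\fF$. Suppose that $\xi$ and $\theta(\xi)$ both lie in $Y'$, where $\theta$ is an automorphism of $\Phi'$ applied entrywise. Then $\Delta(\theta(\xi))=\Delta(\xi)$, so $\theta(\xi)=\xi$, and so $\theta$ is trivial. By compactness, for all large $W$, no two $W$-windows in $Y'$ are related by a nontrivial automorphism. For large $W$, each such window also generates $\Phi'$. By Hall's theorem, the words of $\fF_W$ realize every function of $(\xi_{-W},\ldots,\xi_W)$, which proves the claim.

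\smallskip
\noindent\textbf{Proof of (2).}
Let $\xi\in Y'$. By \eqref{eq:orders}, $f(\xi)$ and $g(\xi)$ are elements of the same order in some $z\Psi_1z^{-1}$. That group acts freely on $\Omega$, so the two elements have the same cycle type, and this type has a repeated cycle length. They are therefore conjugate in $\Alt(\Omega)$. Choose a conjugator depending only on $(\xi_{-K},\ldots,\xi_K)$, and apply the claim.

\smallskip
\noindent\textbf{Proof of (3).}
For $\xi\in Y'$ and an interval $I$, let $\Pi_\xi(I)$ be the product of the elements $f(T^i\xi)$ over $i\in I\cap m\ZZ$, taken in increasing order of $i$.

The blocks $U_0$ and $U_1$ agree in their first $K$ and last $K$ entries. So, if $I$ is occupied by one of these blocks, then $\Pi_\xi(I)$ depends only on which block it is and on $\min I$ modulo $m$. Since $m\mid L$, that residue is the same for all blocks of $\xi$. Hence, if $I$ is occupied by a copy of $A'$ or $B'$, then $\Pi_\xi(I)$ is a product of $e$th powers, and so equals $1$.

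Let $s(\xi)\leq0$ be the first position of the copy of $A'$ or $B'$ that contains position $0$. The function $E(\xi):=\Pi_\xi([s(\xi),0))$ is locally constant, and it satisfies
\[E(T^m\xi)=E(\xi)f(\xi).\]
Indeed, this is immediate when positions $0$ and $m$ lie in the same copy of $A'$ or $B'$, and otherwise both sides equal $1$. By the claim, $E$ is given by some $x\in\fF$. Then $\tau^m(x)\equiv xf$ modulo $\Rel(Y')$, which is (3).
\end{proof}

\section{Concluding remarks and open problems}\label{sec:conclusion}

\subsection{The rate of decay}

We do not expect the rate in Corollary~\ref{cor:main} to be sharp. The logarithm appears because Proposition~\ref{prop:boundary} is efficient only while $|\Sigma_j|$ is at most about $m/j$. In a non-abelian free group with its standard generators, $c(n)/b(n)$ has order $1/n$.

\begin{question}
Does $c(n)=O_{G,S}(b(n)/n)$ hold whenever $G$ is not virtually abelian?
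\end{question}

\subsection{Commuting probability}

Antol\'in, Martino, and Ventura \cite{AMV} made the analogue of Conjecture~\ref{conj:ccm} for the proportion of commuting pairs in $S^n$. We do not prove their conjecture. The following example shows that it has no single-radius form like Theorem~\ref{thm:main}.

\begin{remark}
Let $G=(\ZZ/2\ZZ)\wr(\ZZ/n\ZZ)$, with lamp generator $a$ and shift $t$, and let $S=\{1,t^{\pm1},(at)^{\pm1}\}$. The abelian base group has $2^n$ elements and lies in $S^n$. Sorting words by their displacement $\pm m$ and their overshoots $i$ and $j$ on the two sides gives
\[b(n)\leq2\sum_{m+2i+2j\leq n}2^{m+i+j}\leq16\cdot2^n.\]
So at least a proportion $1/256$ of the pairs in $S^n$ commute. On the other hand, a subgroup of index $q$ contains $t^i$ for some $1\leq i\leq q$, as well as a product of two distinct lamps at distance at most $q$. These two elements do not commute once $n>2q$.
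\end{remark}

\subsection{More restrictive classes of groups}

The group in Theorem~\ref{thm:linear} owes its behavior to a solvable normal subgroup. Question~\ref{qn:bclm} remains open for groups with semisimple Zariski closure, such as $\SL_3(\ZZ)$. Likewise, the construction for Theorem~\ref{thm:amenable} uses infinitely many relations, and we do not know whether Conjecture~\ref{conj:gs} holds for finitely presented amenable groups.

\end{document}
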